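\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\title{The non-Archimedean Hodge-$\mathcal D$-conjecture\\ for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\P{\mathbf{P}}
\def\X{\mathcal{X}}
\def\cC{\mathcal{C}}
\def\cA{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

A surface $X$ over a discretely valued field can acquire new curves when it is reduced to the residue field. The non-Archimedean Hodge-$\mathcal D$-conjecture predicts that $K_1$ of $X$ accounts for them: the boundary map from the higher Chow group $CH^2(X,1)$ to the Picard group of the special fiber should be surjective after tensoring with $\Q$. For a singular special fiber, the target is a group of 1-cycles studied by Consani \cite{Consani}, \cite[section 2]{SreeSS}. Spiess proved the conjecture for products of two elliptic curves with good reduction over a $p$-adic field \cite{Spiess}, after work of Mildenhall \cite{Mildenhall}. Sreekantan obtained results for semistable products of elliptic curves and for principally polarized abelian surfaces \cite{SreeE, SreeA, SreeSS}. He also constructed the predicted cycles on some families of K3 surfaces of degree 2, and he records the conjecture for K3 surfaces in \cite[section 5.2]{SreeK3}. Beilinson's original Archimedean conjecture holds for a general K3 surface, by Chen and Lewis \cite{CL}.

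We prove the conjecture for every smooth projective family of K3 surfaces over a henselian discrete valuation ring (Theorem \ref{good}). The degree, the residue field and the characteristic are arbitrary, and the special fiber may be supersingular. Over $\C[[t]]$, the boundary map is even surjective integrally (Corollary \ref{integral}). We also prove the conjecture for K3 surfaces with arbitrary reduction over any non-Archimedean local field, including $\F_q((t))$ (Theorem \ref{bad}). The model need not be semistable, and we do not assume the Tate conjecture for its components.

Some condition on the canonical bundle is needed. Asakura and Saito showed that the conjecture fails over $p$-adic fields for some surfaces in $\P^3$ of every degree at least 5 \cite{AS}. We do not treat bad reduction over an infinite residue field, and we do not construct cycles over global fields.

The cycles we use are supported on large arrangements of smooth curves. A combination of intersection points of the curves defines a section of the product of their Jacobians, and a zero of that section is an element of $CH^2(X,1)$. Because the canonical bundle is trivial, there are as many parameters as equations. The derivative at a zero is then a square matrix, and the problem is to make it invertible. We show that each triple point of the arrangement contributes a symmetric form of rank one. So it is enough to find an arrangement that is made rigid by its triple points. We get one from von Staudt's proof of the fundamental theorem of projective geometry.

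The dimension count, and the use of rank-one forms coming from singular points, are modeled on Voisin's proof of the integral Hodge conjecture for Calabi-Yau 3-folds \cite{Voisin}. The idea of obtaining a boundary by partially smoothing a reducible curve is used in \cite{Spiess, CL, SreeA, SreeK3}; see also \cite{BHT}. The derivations of the ground field that appear in section \ref{localsection} are familiar from the work of Green and Griffiths on tangent spaces to Chow groups \cite{GG}.

\section{Notation}

For a smooth surface $X$ over a field $K$, an element of $CH^2(X,1)$ is represented by a sum $\sum (C_i,f_i)$, where $f_i$ is a nonzero rational function on a curve $C_i\subset X$ and $\sum \operatorname{div}(f_i)=0$ as a 0-cycle on $X$.

Let $R$ be a henselian discrete valuation ring with fraction field $K$, uniformizer $\pi$ and residue field $k$. A {\it model} of $X$ is a flat projective $R$-scheme $\X$ with generic fiber $X$. Write $Y$ for its special fiber. The {\it boundary map}
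$$\partial\colon CH^2(X,1)\to CH_1(Y)$$
sends $\sum(C_i,f_i)$ to the sum of the divisors of the $f_i$ on the closures of the $C_i$. The boundary of $(C,\pi)$ is the specialization of the curve $C$. The boundary map commutes with pushforward. So, to show that a class has a multiple in the image of $\partial$, we may use cycles defined over a finite extension of $K$. A {\it local field} means a complete discretely valued field with finite residue field.

On a K3 surface $X$, we fix a nonzero 2-form $\sigma$. In every characteristic $H^0(X,TX)=0$, by Rudakov and Shafarevich \cite{RS}. For a smooth geometrically connected curve $C\subset X$, the map $n\mapsto \sigma(n,\cdot)$ identifies the normal bundle of $C$ with $K_C$. Since $H^1(X,O)=0$, the tangent space to the linear system $|C|$ at $C$ is $H^0(C,K_C)$. The tangent space to $\Jac(C)$ at zero is the dual space.

\section{Examples}

The {\it decomposable} elements of $CH^2(X,1)$ are the sums of norms of elements $(C,a)$ with $a$ constant. Their boundaries lie in the image of $\Pic(X)_{\Q}$. So our theorems give lower bounds for the number of independent indecomposable elements. Write $\rho(X)$ for the rank of $\Pic(X)$.

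\begin{example}
Let $\X$ be the quartic $x^4+y^4+z^4+w^4+\pi G=0$, for any quartic form $G$ over $R$. If $R=\C[[t]]$, then $\Pic(Y)$ has rank 20, and Theorem \ref{good} gives at least $20-\rho(X)$ independent indecomposable elements. If $R=\F_{p^2}[[t]]$ with $p\equiv 3\pmod 4$, then $Y$ is supersingular, and we get at least $22-\rho(X)$. In the second case $Y$ is uniruled, and so arguments that depend on the rigidity of rational curves on $Y$ do not apply directly.
\end{example}

\begin{example}
Over a local field, consider the quartic $xyzw+\pi G=0$. Suppose that the reduction of $G$ has four distinct rational zeros on each edge of the coordinate tetrahedron, none of them a vertex. Blowing up the four planes in turn gives a regular model. The Picard groups of the four components have total rank $4+24$, and the six double curves give six independent relations in $CH_1(Y)$. Having degree zero against every component imposes three conditions. So the image of $\partial$ has rank $19$, by Theorem \ref{bad}.
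\end{example}

\section{Triple points}

Let $X$ be a K3 surface over a field. An {\it arrangement} is a finite family $(C_i)$ of smooth geometrically connected curves on $X$. A {\it crossing} $(C_i,C_j,x)$ is a rational point $x$ at which $C_i$ and $C_j$ meet transversally. It determines the divisor $x$ on $C_i$ and the divisor $-x$ on $C_j$. A {\it relation} is a $\Z$-linear combination $\lambda$ of crossings whose divisor has degree zero on each curve.

Crossings persist when the curves move. So $\lambda$ defines a section $s_\lambda$ of the abelian scheme $\prod \Jac(C_i)$ over an \'etale neighborhood of the given point in $\prod |C_i|$. Where $s_\lambda$ vanishes, the divisor of $\lambda$ on each $C_i$ is the divisor of a function $f_i$, and $\sum (C_i,f_i)$ is an element of $CH^2(X,1)$. The derivative of $s_\lambda$ at a zero is a bilinear form on
$$V=\bigoplus_i H^0(C_i,K_{C_i}).$$
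The zero is {\it simple} if this form is nondegenerate.

A {\it triangle} is a relation of the form
$$\tau=(C_1,C_2,x_{12})+(C_2,C_3,x_{23})+(C_3,C_1,x_{31}).$$
We call it a {\it triple point} if its three vertices are the same point $x$. In that case, choose nonzero tangent vectors $w_i$ to $C_i$ at $x$ with $w_1+w_2+w_3=0$, and define a linear form on $V$ by
$$\ell_\tau(\omega)=\omega_1(w_1)+\omega_2(w_2)+\omega_3(w_3).$$
Think of $\omega_i=\sigma(n_i,\cdot)$ as a normal vector field $n_i$. Then $\ell_\tau$ vanishes exactly when $n_1(x),n_2(x),n_3(x)$ come from a single vector $\xi\in T_xX$, that is, when the three curves remain concurrent to first order.

\begin{lemma}
\label{triple}
For a triple point $\tau$, the section $s_\tau$ vanishes at the given arrangement, and its derivative there is $\sigma(w_1,w_2)^{-1}\,\ell_\tau\otimes\ell_\tau$.
\end{lemma}

\begin{proof}
The divisors of $\tau$ on $C_1,C_2,C_3$ are $x_{12}-x_{31}$, $x_{23}-x_{12}$ and $x_{31}-x_{23}$, and these are zero at the given arrangement. Move the curves by normal fields $n=(n_i)$, and let $\xi_{ij}$ be the velocity of $x_{ij}$. The vectors $\xi_{12}-\xi_{31}$, $\xi_{23}-\xi_{12}$, $\xi_{31}-\xi_{23}$ are tangent to $C_1,C_2,C_3$ and have sum zero. So they equal $aw_1,aw_2,aw_3$ for one scalar $a$. The derivative of $s_\tau$ in the direction $n$, paired with $\omega$, is therefore $a\,\ell_\tau(\omega)$. Finally,
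$$\ell_\tau(n)=\sigma(\xi_{12},w_1+w_2)+\sigma(\xi_{31},w_3)=-a\,\sigma(w_1,w_3)=a\,\sigma(w_1,w_2).\qedhere$$
\end{proof}

We now work out what triple points say about hyperplane sections. Let $H$ be the cube of a very ample line bundle. Then the general member of $|H|$ through any given point is smooth. Put $W=H^0(X,H)$, of dimension $g+1$, and write $C_f$ for the curve $f=0$.

A {\it field} $v$ on a subset of $|H|$ is a choice of a tangent vector at each point, with no continuity assumed. We write it as $f\mapsto v(f)\in W/\langle f\rangle$, homogeneous of degree one. It agrees at a point $x\in C_f$ with a vector $\xi\in T_xX$ when $v(f)(x)+df(\xi)=0$.

Suppose that $C_f$, $C_{f'}$ and $C_{f+tf'}$ are smooth and that $C_f\cap C_{f'}$ is reduced. If $\ell_\tau(v)=0$ for the triple points at all points of $C_f\cap C_{f'}$, then
\begin{equation}
\label{line}
v(f+tf')\equiv v(f)+t\,v(f') \pmod{\langle f,f'\rangle}.
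\end{equation}
Indeed, the difference of the two sides vanishes on $C_f\cap C_{f'}$. So its restriction to $C_f$ is a constant multiple of $f'$.

Each $A\in \End(W)$ gives a {\it linear field} $f\mapsto Af$, which satisfies (\ref{line}). Given a basis $f_0,\ldots,f_g$ of $W$, write
$$e(x)=f_0+x_1f_1+\cdots+x_gf_g.$$
The {\it frame} of the basis consists of the $g+2$ points $f_0,\ldots,f_g,e(1,\ldots,1)$. There is a unique linear field with given values on the frame. The next lemma is the infinitesimal form of von Staudt's argument.

\begin{lemma}
\label{staudt}
Let $S$ be a subring of the ground field. Let $v$ be a field that vanishes on the frame and satisfies (\ref{line}) for all $t\in S$ and all pairs $(f,f')$ of the form
$$(e(x),f_i),\qquad (f_1,f_j),\qquad (e(x),f_1+sf_j),$$
where $x\in S^g$, $s\in S$, $i\geq 1$ and $j\geq 2$. Then there is a function $\varphi$ on $S$ with $\varphi(0)=\varphi(1)=0$ such that, for all $x\in S^g$ and $b,s,t\in S$,
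\begin{equation}
\label{derivation}
v(e(x))=\sum_{i=1}^g \varphi(x_i)f_i,\qquad \varphi(b+st)=\varphi(b)+s\varphi(t)+t\varphi(s).
\end{equation}
In particular, $\varphi$ is a derivation.
\end{lemma}

\begin{proof}
Modulo $e(x)$, we can write $v(e(x))=\sum_{i\geq 1}v_i(x)f_i$ in a unique way. The pairs of the first kind show that $v_i(x)$ does not change when we change any coordinate other than $x_i$. So $v_i(x)=\varphi_i(x_i)$, where $\varphi_i$ is the restriction of $v_i$ to the $i$th axis, and $\varphi_i(0)=\varphi_i(1)=0$. The pairs of the second kind show that $v(f_1+sf_j)=h_j(s)f_j$ for some function $h_j$. The pair $(f_0+bf_j,f_1+sf_j)$ now gives
$$\varphi_j(b+st)=\varphi_j(b)+s\varphi_1(t)+t\,h_j(s).$$
Taking $b=0$ and $t=1$ shows that $h_j=\varphi_j$. Taking $b=0$ and $s=1$ then shows that $\varphi_j=\varphi_1$.
\end{proof}

We will use one feature of this proof. Each single instance of (\ref{derivation}) is an $S$-linear combination of coordinates of instances of (\ref{line}), and the number of instances used is bounded in terms of $g$.

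\begin{lemma}
\label{scalar}
Let $A\in\End(W)$. If the vector field on $\P^g$ defined by the transpose $A^t$ is tangent to $X$, then $A$ is a scalar, and so its linear field is zero.
\end{lemma}

\begin{proof}
The vector field vanishes on $X$, since $H^0(X,TX)=0$. So every point of $X$ is an eigenvector of $A^t$. But $X$ is irreducible and spans $\P^g$.
\end{proof}

\section{K3 surfaces with good reduction}

Here we prove the first main theorem, assuming a statement about arrangements on the special fiber (Proposition \ref{simple}). That statement is proved in the next section.

\begin{theorem}
\label{good}
Let $R$ be a henselian discrete valuation ring, and let $\X$ be a smooth projective $R$-scheme whose fibers $X$ and $Y$ are K3 surfaces. Then
$$\partial\colon CH^2(X,1)\to \Pic(Y)$$
has finite cokernel.
\end{theorem}

\begin{proof}
Since $\Pic(Y)$ is finitely generated, it suffices to show that each $L\in \Pic(Y)$ has a positive multiple in the image. We may replace $R$ by a finite unramified extension. Let $H$ be the cube of a relatively very ample line bundle on $\X$. Choose $m$ so large that $L_1=L+mH$ and $L_2=mH-L$ are very ample on $Y$ and $H^1(Y,2mH)=0$. Since $H|_Y$ is in the image of $\partial$, it is enough to treat $L_1$.

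Apply Proposition \ref{simple} to $Y$ over $\overline k$. It gives curves $C_1\in|L_1|$ and $C_2\in|L_2|$ that meet transversally in points $x_1,\ldots,x_e$, curves $D_j\in |H|$, and a relation $Nr+\mu$ whose section has a simple zero at this arrangement. Here $N>0$,
$$r=(C_1,C_2,x_2)-(C_1,C_2,x_1),$$
and $\mu$ is a sum of triangles with no vertex among the $x_i$. A simple zero is defined over a separable extension of $k$. So we can assume that all the curves, all the vertices and all the $x_i$ are defined over $k$.

Consider the nodal curve $C=C_1+C_2$ as a point of the linear system $|2mH|$ over $R$. On an \'etale neighborhood of that point, the universal curve has local equation $uv=a_i$ near $x_i$. The tangent space to $|2mH|_k$ is $H^0(C,\omega_C)$, and $da_i$ is a nonzero multiple of the residue at $x_i$. Let $S$ be the subscheme $a_2=\cdots=a_e=0$. A section of $\omega_C$ with no residues at $x_2,\ldots,x_e$ has no residue at $x_1$. So the tangent space to $S_k$ is
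$$H^0(C_1,K_{C_1})\oplus H^0(C_2,K_{C_2}),$$
which has codimension $e-1$. Therefore $S$ is smooth over $R$ at $C$, and $S_k$ is \'etale locally the same as $|C_1|\times|C_2|$.

Separate the branches of the universal curve over $S$ along the nodes $x_2,\ldots,x_e$. After shrinking $S$, this gives a family $\cC\to S$ of curves of compact type, with a map to $\X$. It is smooth where $a_1\neq 0$. Over $\{a_1=0\}$, it is the union of two smooth families $\cC_1$ and $\cC_2$. If $a_1$ vanishes on some $R$-point of $S$ through $C$, then $C_1$ lifts to $\X$, and we are done. So assume that it does not.

Then $\cC_1$ is a Cartier divisor on $\cC$, with local equation $u=0$ at the node. Let $x_2'$ and $x_2''$ be the two sections of $\cC$ over the node $x_2$, with $x_2'$ meeting $C_1$. The line bundle $O(x_2'-x_2''+\cC_1)$ restricts to $O(x_2-x_1)$ on $C_1$ and to $O(x_1-x_2)$ on $C_2$, and likewise on every fiber over $S_k$. So it defines a section $\widetilde s_r$ of the abelian scheme $\Pic^0(\cC/S)$ that extends $s_r$.

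The vertices of $\mu$ are away from the nodes. So $s_\mu$ extends to a section $\widetilde s_\mu$ of $\Pic^0(\cC/S)\times\prod\Jac(D_j)$ over an \'etale neighborhood in $S\times_R\prod_j|H|$. On the special fiber, $N\widetilde s_r+\widetilde s_\mu$ has a simple zero. By Hensel's lemma, that zero lifts to an $R$-point $b$.

At $b$, we get rational functions on $\cC_b$ and on the lifts of the $D_j$. Their divisors are those of $\mu$, plus $N(x_2'-x_2''+\cC_1)$ on $\cC_b$. The horizontal parts cancel in $\X$. So the functions define an element of $CH^2(X,1)$, with boundary
$$N\cdot\operatorname{ord}(a_1(b))\cdot [C_1].$$
Since $a_1(b)$ is a nonzero element of the maximal ideal, this is a positive multiple of $L_1$.
\end{proof}

\begin{corollary}
\label{integral}
In Theorem \ref{good}, suppose that $k$ is separably closed. If $k$ has characteristic $p>0$, then the cokernel of $\partial$ is a finite $p$-group. If $k$ has characteristic zero, then $\partial$ is surjective and $CH_0(X)$ is torsion-free.
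\end{corollary}

\begin{proof}
Let $n$ be invertible in $R$. The group $CH^2(\X)[n]$ is a quotient of the motivic cohomology group $H^3(\X,\Z/n(2))$. That group injects into the \'etale cohomology group $H^3(\X,\mu_n^{\otimes 2})$, by the Merkurjev-Suslin theorem and \cite[Theorem 1.2]{Geisser}. By proper base change, the last group is $H^3(Y,\mu_n^{\otimes 2})=0$. Now apply Theorem \ref{good} to the localization sequence
$$CH^2(X,1)\to \Pic(Y)\to CH^2(\X)\to CH_0(X)\to 0.\qedhere$$
\end{proof}

\section{Hyperplane sections over a finite field}

It remains to produce the simple zero used above. We first show that the arrangement of all smooth hyperplane sections over a large finite field is rigid. The averaging step in the proof is of the kind used in linearity testing \cite{BLR}.

\begin{lemma}
\label{finite}
Let $X$ be a K3 surface over $\overline{\F}_p$, with $H$ the cube of a very ample line bundle. Fix a finite field of definition. For a sufficiently large and divisible extension $\F_q$ of that field, let $\cA$ be the arrangement of all smooth members of $|H|(\F_q)$. Then the forms $\ell_\tau$, for the triple points $\tau$ of $\cA$ over $\overline{\F}_p$, span $V^*$.
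\end{lemma}

\begin{proof}
Let $v$ be a field on $\cA$, with coefficients in $\overline{\F}_p$, that is killed by every $\ell_\tau$. We have to show that $v=0$. The constants in $O(1/q)$ below depend only on $X$ and $H$.

Choose a basis $f_0,\ldots,f_g$ over $\F_q$ at random. Consider one instance of (\ref{line}), given by fixed coordinates in this basis. With probability $1-O(1/q)$, its three curves are smooth and their pencil has reduced base locus, by Bertini's theorem. Then that instance holds for $v$. Likewise, the frame lies in $\cA$ with probability $1-O(1/q)$. In that case, let $A$ be the linear field that agrees with $v$ on the frame.

Fix $x\in\F_q^g$, and write $x_i=y_i^p$. Apply the proof of Lemma \ref{staudt} to $v-A$. The identity $\varphi(y_i^p)=py_i^{p-1}\varphi(y_i)=0$ takes fewer than $p$ uses of the Leibniz rule. So the equation $(v-A)(e(x))=0$ follows from a number of instances of (\ref{line}) that is bounded independently of $q$. It therefore holds with probability $1-O(1/q)$. Averaging over $x$, we find one linear field $A$ that agrees with $v$ on a subset $\cA'\subset\cA$ of density $1-O(1/q)$ in $|H|(\F_q)$.

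Let $C_f$ be any member of $\cA$. A proportion $1-O(1/q)$ of the $\F_q$-pencils through $C_f$ have reduced base locus and contain two other members of $\cA'$. For each such pencil $\langle f,f'\rangle$, equation (\ref{line}) gives that $(v-A)(f)\in\langle f,f'\rangle$. Using two of these pencils, we see that $v=A$ on all of $\cA$.

Let $x\in X(\F_q)$. The members of $\cA$ through $x$ have density $1-O(1/q)$ among the $\F_q$-hyperplanes through $x$. So they span the space of sections vanishing at $x$, and three of them have distinct tangent lines. Every other member through $x$ is transverse to two of those three. Hence there is one vector $\xi\in T_xX$ that agrees with $v$ on all of them. This means that the vector field $A^t$ on $\P^g$ is tangent to $X$ at $x$.

For $\F_q$ large and divisible enough, a section of the normal bundle $N_{X/\P^g}$ that vanishes on $X(\F_q)$ is zero. So $A^t$ is tangent to $X$ everywhere, and $v=0$ by Lemma \ref{scalar}.
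\end{proof}

\begin{proposition}
\label{simple}
Let $X$ be a K3 surface over an algebraically closed field. Let $L_1$ and $L_2$ be very ample line bundles, and let $H$ be the cube of a very ample line bundle. Then there are
\begin{itemize}
\item smooth curves $C_1\in|L_1|$ and $C_2\in|L_2|$ meeting transversally, and distinct points $x_1,x_2\in C_1\cap C_2$,
\item finitely many smooth curves $D_j\in|H|$,
\item a sum $\mu$ of triangles on these curves, with no vertex in $C_1\cap C_2$, and an integer $N>0$,
\end{itemize}
such that $s_{Nr+\mu}$ has a simple zero at this arrangement. Here $r=(C_1,C_2,x_2)-(C_1,C_2,x_1)$.
\end{proposition}

\begin{proof}
First let the field be $\overline{\F}_p$. Choose any smooth transverse $C_1$ and $C_2$, and two of their intersection points. On each $C_i$, choose $g(C_i)$ points outside $C_1\cap C_2$ at which no nonzero 1-form vanishes simultaneously. Take $q$ as in Lemma \ref{finite}, with all these data defined over $\F_q$, and let the $D_j$ be the members of $\cA$.

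By Lemma \ref{finite}, we can select triple points of $\cA$ whose forms $\ell_\tau$ are a basis for the dual of $\bigoplus_j H^0(D_j,K_{D_j})$. At each chosen point of $C_i$, add one triple point formed by $C_i$ and two members of $\cA$. The forms $\ell_\tau$ are now a basis of $V^*$ for the whole arrangement. Let $\mu$ be the sum of these triple points. By Lemma \ref{triple}, $s_\mu$ has a simple zero.

The value of $s_r$ at our arrangement is a point of an abelian variety over $\overline{\F}_p$, and so it has finite order $N_0$. For $N=pN_0$, the section $s_{Nr}$ vanishes there and has derivative zero. So $s_{Nr+\mu}$ has a simple zero.

Over any algebraically closed field, spread out $X,L_1,L_2,H$ over a finitely generated subring $T$, in such a way that the three linear systems form projective bundles over $T$. Apply the first case at a geometric closed point of $\Spec T$. The arrangements with marked crossings, subject to the open conditions in the statement, form a smooth $T$-scheme. The zero scheme of $s_{Nr+\mu}$ in it is \'etale over $T$ at the point we have found. So its \'etale locus dominates $\Spec T$ and has a point over the given field. This proves the proposition, and with it Theorem \ref{good}.
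\end{proof}

\section{K3 surfaces over a local field}

We turn to arbitrary reduction. The construction of the required arrangements is again deferred to the next section (Proposition \ref{newton}).

\begin{theorem}
\label{bad}
Let $X$ be a K3 surface over a local field $K$ of any characteristic. Let $\X$ be a regular model of $X$, and let $Y_i$ be the reduced irreducible components of its special fiber $Y$. Then the image of
$$\partial\colon CH^2(X,1)_{\Q}\to CH_1(Y)_{\Q}$$
is the space of classes $\gamma$ with $\gamma\cdot Y_i=0$ for all $i$.
\end{theorem}

When $\X$ is strictly semistable, this space is the group $PCH^1(Y)$ in the conjecture \cite[section 2]{SreeSS}, because $CH_0(Y_i)_{\Q}\cong\Q$ over a finite field.

\begin{proof}
A boundary is rationally equivalent to zero on $\X$, and so it has degree zero against each $Y_i$. Conversely, let $\gamma\cdot Y_i=0$ for all $i$. This condition survives unramified extension of $K$, since conjugate components have the same degree on $\gamma$. So we can assume that the $Y_i$ are geometrically irreducible. From now on, instead of regularity, we only use that $\X$ is normal and that the $Y_i$ are $\Q$-Cartier.

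Let $\Gamma$ be the quotient of $CH_1(Y)_{\Q}$ by the specializations of curves on $X$. Since those are boundaries, we can work in $\Gamma$.

Let $C$ be a smooth geometrically connected curve on $X_{K'}$, for a finite extension $K'$ of $K$, and let $D$ be a divisor of degree zero on $C$. Choose a regular model $\cC$ of $C$ with a morphism $\nu\colon\cC\to\X$. There is a vertical $\Q$-divisor $F$ such that $\overline D+F$ has degree zero on every vertical curve. It is unique up to multiples of the fiber. Define
$$\partial(C,D)=\nu_*F\in\Gamma.$$
This does not depend on $\cC$, and extending $K'$ multiplies it by the degree of the extension. For a relation $\lambda$, let $\partial\lambda$ be the sum of these classes over the curves of the arrangement. If $s_\lambda$ vanishes, then $\partial\lambda$ is the boundary of the corresponding element of $CH^2(X,1)$.

\begin{lemma}
\label{constant}
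The class $\partial(C,D)$ is locally constant as $C$ moves in $|C|(K')$ and the points of $D$ move in $C(K')$.
\end{lemma}

\begin{proof}
Let $R'$ be the ring of integers of $K'$. The closure of $C$ in $\X_{R'}$ can be resolved by normalizations and blow-ups of closed points \cite{Lipman}. Each step is the blow-up of an ideal containing a power of $\pi$, and hence so is the composite. Blowing up the same subscheme in $\X_{R'}$ gives a model $\widetilde\X$ in which the closure $\cC$ of $C$ is regular.

The Hilbert scheme of $\widetilde\X$ is projective over $R'$, and so its $R'$-points and $K'$-points form the same topological space. If $C'$ is close to $C$, it follows that its closure $\cC'$ is equal to $\cC$ modulo $\pi^2$. Then $\cC'$ is regular, and it has the same special fiber as $\cC$, with the same intersection matrix. Nearby points have the same reduction in $\widetilde\X$. So $F$ is unchanged.
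\end{proof}

\begin{lemma}
\label{twocurves}
Over a finite separable extension of $K$, there is a relation $r$ on two curves $C_1,C_2$ such that $\partial r$ is a positive multiple of $\gamma$.
\end{lemma}

\begin{proof}
Choose a hypersurface section of $\X$ that contains the support of a cycle representing $\gamma$ and contains no $Y_i$. These are conditions on the equation modulo $\pi$. So we can also make the generic fiber $C_1$ smooth. On a regular model $\nu\colon \cC_1\to\X$, there is a vertical $\Q$-divisor $F$ with $\nu_*F=\gamma$.

Each component of the special fiber of $\cC_1$ is the only one met by the closure of some closed point of $C_1$. We can take that point to be separable over $K$, since separable points are dense. So there is a $\Q$-divisor $D$, supported at separable points, such that $\overline D+F$ has degree zero on all vertical curves. After multiplying $\gamma$ by a positive integer, $D$ is integral. It has degree zero, and $\partial(C_1,D)=\gamma$. By the projection formula,
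$$\overline D\cdot Y_i=-\gamma\cdot Y_i=0.$$

Let $Z\subset\X$ be the closure of the support of $D$. It meets $Y$ in a finite set. We apply Bertini's theorems to the hypersurface sections of high degree containing $Z$. After an unramified extension, there is one that meets each $Y_i$ in an irreducible and generically reduced curve, not contained in the singular locus of $\X$ or in another component. Changing the equation by a multiple of $\pi$, we can make its generic fiber $C_2$ smooth and transverse to $C_1$ along $D$.

This section is regular at the generic points of its special fiber. So its normalization has exactly one vertical component $E_i$ over each $Y_i$. Let $\nu\colon\cC_2\to\X$ be a resolution of the normalization. Then $\nu^*Y_i$ is the strict transform $\widetilde E_i$ plus exceptional curves. Let $F_2$ be the exceptional $\Q$-divisor for which $\overline D+F_2$ is orthogonal to all exceptional curves. Then
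$$(\overline D+F_2)\cdot \widetilde E_i=(\overline D+F_2)\cdot\nu^*Y_i=\overline D\cdot Y_i=0.$$
Hence $\partial(C_2,D)=\nu_*F_2=0$. Pass to a separable extension over which the points of $D$ are rational, and let $r$ be the relation with divisor $D$ on $C_1$ and $-D$ on $C_2$.
\end{proof}

We return to the proof of Theorem \ref{bad}. Consider the following condition.
\begin{itemize}
\item[$(*)$] Either $K$ has characteristic zero, or the derivation $\theta=d/d\pi$ of $K$ does not lift to $X$.
\end{itemize}
The second alternative says that the Kodaira-Spencer class of $\theta$ in $H^1(X,TX)$ is not zero. So $(*)$ is preserved by finite separable extensions.

Suppose that $(*)$ holds. Apply Proposition \ref{newton} to the relation $r$ of Lemma \ref{twocurves}. We get a relation $Nr'+\mu$ whose section vanishes. Here $r'$ is an arbitrarily small deformation of $r$, and $\mu$ is a sum of arbitrarily small triangles on curves in a fixed compact family. By Lemma \ref{constant} and compactness, $\partial r'=\partial r$ and $\partial\mu=0$. So a positive multiple of $\gamma$ is a boundary.

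Suppose next that $K$ has characteristic $p$ and that $\theta$ lifts to $X$. The $p$th power of the lift is a vector field on $X$, and so it is zero. By Cartier descent, $X$ is defined over $K^p$. That is, $X$ is the Frobenius twist of a K3 surface $X_1$ over $K$, and we have the relative Frobenius $X_1\to X$. Let $\X_1$ be the normalization of $\X$ in $K(X_1)$. The map $\X_1\to\X$ is a finite universal homeomorphism. So the components of the special fiber of $\X_1$ are geometrically irreducible and $\Q$-Cartier, and $\gamma$ is the pushforward of a class with degree zero against all of them. It therefore suffices to treat $\X_1$. If repeating this step leads to a surface satisfying $(*)$, we are done.

Otherwise, $X$ is defined over $K^{p^n}$ for every $n$. So is the class of a polarization, because the Picard scheme of a K3 surface is \'etale. Polarized K3 surfaces of a given degree form a separated Deligne-Mumford stack of finite type \cite[Chapter 5]{Huybrechts}. The residue field of the point $X$ in its coarse moduli space lies in $\bigcap K^{p^n}$, which is finite. So $X$ becomes constant over a finite separable extension $K'$. Enlarge $K'$ so that the relation $r$ of Lemma \ref{twocurves} is defined over it.

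The theorem holds for the constant model $\X_0$ of $X_{K'}$, since every curve in its special fiber lifts. It remains true when we blow up a regular model along a connected regular center in the special fiber. Indeed, the kernel of the pushforward on $CH_1(Y)_{\Q}$ is spanned by the lines in the fibers of the exceptional divisor $E$ \cite[Example 1.8.1]{Fulton}. Over a finite field their classes are all proportional, and they have nonzero degree against $E$. So a class with degree zero against all components is determined by its pushforward.

By principalization of ideals on regular excellent 3-folds \cite[Proposition 4.4]{CP}, some sequence of such blow-ups of $\X_0$ gives a model $\widetilde\X$ with a morphism to $\X$. Compute $\partial r$ on $\widetilde\X$. It has degree zero against every component, by the projection formula and the cancellation of the horizontal parts. So it is a boundary. Pushing forward to $\X$ shows that a positive multiple of $\gamma$ is a boundary.
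\end{proof}

\section{Hyperplane sections over a local field}
\label{localsection}

Throughout this section, $X$ is a K3 surface over a local field $K$ satisfying $(*)$, and $C_1,C_2$ are smooth geometrically connected curves on $X$. We replace the finite geometry of Lemma \ref{finite} by a compact open set of hyperplane sections, and we replace rigidity by an inequality.

After a finite separable extension, the residue field has at least three elements, and we can choose a basis $s_0,\ldots,s_g$ of $W$ as follows. The curve $s_0=0$ is smooth and meets $C_1$ and $C_2$ transversally in rational points. The scheme $s_0=s_1=0$ consists of $d=H^2$ distinct rational points $p_1,\ldots,p_d$. The section $s_2$ is nonzero at these points, and $(s_i/s_2)(p_a)\in R$ for all $i$ and $a$. For a large integer $n$, consider the sections
$$f_c=s_0-\pi^nc_1s_1-\pi^{2n}(c_2s_2+\cdots+c_gs_g),\qquad c\in R^g.$$
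They form a compact set $\cP\cong R^g$ of smooth curves $C_c$.

Near $p_a$, use the coordinates $x=\pi^{-n}s_1/s_2$ and $y=\pi^{-2n}s_0/s_2$, and let $\Omega_a\subset X(K)$ be the polydisc $x,y\in R$. For $n$ large, $C_c\cap\Omega_a$ is the graph of a convergent power series $y=\gamma_a(x,c)$ with coefficients in $R$. Moreover,
$$\gamma_a(x,c)\equiv c_1x+c_2+(\text{a linear form in }c_3,\ldots,c_g)\pmod\pi.$$
Fix such an $n$. Call $c$ and $c'$ {\it separated} if $c_1-c_1'$ is a unit. By Hensel's lemma, two separated curves meet transversally in one point of each $\Omega_a$, and these are all their intersection points. Also, through each point of $\Omega_a$ there is a curve $C_c$ with any given values of $c_1,c_3,\ldots,c_g$.

Let $\cT$ be the set of triple points formed by three pairwise separated curves in $\cP$. It is compact. For $\tau\in\cT$, normalize $\ell_\tau$ by requiring that $dx(w_1)=1$. Then $\ell_\tau$ and $\sigma(w_1,w_2)^{\pm1}$ are bounded on $\cT$. A field on $\cP$ is a function $v\colon R^g\to K^g$. All norms below are maximum norms.

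\begin{lemma}
\label{uniform}
There is a constant $M$ such that every bounded field $v$ on $\cP$ satisfies
$$\sup_{c}|v(c)|\leq M\sup_{\tau\in\cT}|\ell_\tau(v)|.$$
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be an upper bound for the numbers $|\ell_\tau(v)|$. Write $\approx$ for equality up to an error bounded by a constant times $\epsilon$, where the constant does not depend on $v$.

At a point of $\Omega_a$, choose three pairwise separated curves through it. Every other curve of $\cP$ through the point is separated from two of them. So there is a vector $\xi$ such that $v(f_c)+df_c(\xi)\approx 0$ at that point, for all $C_c$ through it. For $c$ and $c'$ separated, evaluation at the $d$ base points is injective on $W/\langle f_c,f_{c'}\rangle$. By compactness, this holds with a uniform bound. Therefore (\ref{line}) holds up to $\approx$ whenever $t\in R$, the sections $f$ and $f'$ are $R$-multiples of separated members of $\cP$, and $f+tf'$ defines a member of $\cP$.

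Identify $W$ with $K^{g+1}$ so that $f_c=(1,c)$. Choose $\zeta\in R$ not congruent to 0 or 1, and take the basis
$$f_0=(1,0,\ldots,0),\quad f_1=\pi(1,1,0,\ldots,0),\quad f_j=\pi^2(1,\zeta,0,\ldots,1,\ldots,0)\ \ (j\geq2),$$
where the last 1 is in the place of $c_j$. For $x\in R^g$ and $s\in R$, the sections $e(x)$, $f_1+sf_j$ and $f_j$ define members of $\cP$ with $c_1\equiv 0$, $1$ and $\zeta$, respectively. So the pairs in Lemma \ref{staudt}, for $S=R$, are all separated.

Let $A$ be the linear field that agrees with $v$ on the frame. By the remark after Lemma \ref{staudt}, the identities (\ref{derivation}) hold for $v-A$ up to $\approx$, with a bounded function $\varphi\colon R\to K$. Thus $\varphi$ induces a derivation $R\to K/I$, where $I$ is a ball whose radius is a constant times $\epsilon$. Since $\varphi$ is bounded, the Leibniz rule shows that this derivation vanishes on a power of the maximal ideal. It also vanishes on the roots of unity of order prime to $p$. In characteristic zero, it is therefore killed by the different of $K$ over $\Q_p$, and so $\varphi\approx0$. In characteristic $p$, we get $\varphi\approx\varphi(\pi)\,\theta$.

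In characteristic $p$, define $v_\theta(\sum y_if_i)=\sum\theta(y_i)f_i$. This is a bounded field on $\cP$ that satisfies (\ref{line}) exactly. In characteristic zero, put $v_\theta=0$ and $\theta=0$. Let $E$ be the finite-dimensional space spanned by $v_\theta$ and the linear fields. We have shown that there is $v_0\in E$ with $v\approx v_0$ at all the points $e(x)$, $x\in R^g$. These points include a ball $\pi^mR^g\subset\cP$ with $m>0$.

We next extend this to all of $\cP$. Let $c_1$ be a unit, and let $c'$ be in the ball. Then $c$ and $c'$ are separated, and $c'+\pi^m(c-c')$ is also in the ball. By (\ref{line}), $(v-v_0)(c)\approx0$ modulo the line spanned by $c-c'$. Taking $c'=0$ and $c'=(0,\pi^m,0,\ldots,0)$ gives $(v-v_0)(c)\approx0$. When $c_1$ is not a unit, repeat the argument with a ball around $(1,0,\ldots,0)$. So $v\approx v_0$ on $\cP$, and hence $\ell_\tau(v_0)\approx0$ for all $\tau\in\cT$.

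All norms on $E$ are equivalent. So it remains to show that an element $v_0=A+av_\theta$ of $E$ killed by every $\ell_\tau$ is zero. Let $\hat x\in W^*$ represent a point of $\Omega_1$, and let $\theta$ act on its coordinates in the basis dual to $(f_i)$. There is a vector $\xi$, tangent at $\hat x$ to the cone over $X$, such that $v_0(f_c)(\hat x)+f_c(\xi)=0$ whenever $f_c(\hat x)=0$. Applying $\theta$ to the equation $f_c(\hat x)=0$ gives $v_\theta(f_c)(\hat x)=-f_c(\theta\hat x)$. These sections $f_c$ span the annihilator of $\hat x$. So $A^t\hat x-a\,\theta\hat x$ is tangent to the cone.

Let $G$ be a form in the ideal of $X$, and let $G^\theta$ be obtained by applying $\theta$ to its coefficients. Then $dG(\theta\hat x)=-G^\theta(\hat x)$. So $dG(A^t\hat x)+aG^\theta(\hat x)$ vanishes on $\Omega_1$, and hence on $X$. In other words, the derivation $A+a\theta$ of the homogeneous coordinate ring of $\P^g$ preserves the ideal of $X$. It lifts $a\theta$ to $X$. By $(*)$, we have $a\theta=0$. Then $v_0=0$ by Lemma \ref{scalar}.
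\end{proof}

\begin{proposition}
\label{newton}
With $K$ and $\cP$ as above, let $r$ be a relation on $C_1,C_2$. Then there is an arrangement consisting of curves $C_i'\in|C_i|(K)$ and finitely many members of $\cP$, together with a sum $\mu$ of triangles and an integer $N>0$, such that $s_{Nr'+\mu}$ vanishes. Here $r'$ is the deformation of $r$ to $C_1',C_2'$. The curves $C_i'$ can be taken arbitrarily close to $C_i$, and the triangles arbitrarily small.
\end{proposition}

\begin{proof}
Every $K$-point of $C_i$ near a point of $C_i\cap\{s_0=0\}$ lies on two members of $\cP$ that are transverse there to each other and to $C_i$. Choose $g(C_i)$ such points at which no nonzero 1-form on $C_i$ vanishes simultaneously. This gives a finite set $\cT'$ of triple points, involving a finite set $\cA_0\subset\cP$.

Choose analytic coordinates on $|C_1|$ and $|C_2|$ near the given curves. Near the zero sections of the Jacobians, use parameters whose differentials are the 1-forms corresponding to the coordinate vector fields on the base. Finitely many such charts cover $\cP$.

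Let $\delta>0$ be small. Choose a finite set $\cA\subset\cP$ containing $\cA_0$, and a retraction $\beta\colon\cP\to\cA$ that moves each point by at most $\delta$. We use the arrangement $b$ formed by $C_1$, $C_2$ and $\cA$. A field $v$ on $\cA$ gives a bounded field $v\circ\beta$ on $\cP$. By Lemma \ref{uniform}, the linear forms $v\mapsto\ell_\tau(v\circ\beta)$, for $\tau\in\cT$, generate an $R$-lattice in the dual of $(K^g)^{\cA}$. Select a basis of this lattice from among them. The maximum over the basis equals the supremum over $\cT$. So the matrix of the selected forms has an inverse of norm at most $M$.

Adding the forms from $\cT'$ gives a block triangular square matrix $\Lambda$, whose inverse is bounded independently of $\delta$. Put
$$Q=\Lambda^t\operatorname{diag}\big(\sigma(w_1,w_2)^{-1}\big)\Lambda.$$
Then $|Q^{-1}|\leq M_1$, with $M_1$ independent of $\delta$.

For each selected $\tau\in\cT$, applying $\beta$ to its three curves gives a nearby triangle on $\cA$. Let $\mu$ be the sum of these triangles and the elements of $\cT'$. Write $\Phi(h)=s_\mu(b+h)$ in our coordinates. We claim that there are constants $\rho_0$ and $M_2$, independent of $\delta$, such that
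\begin{equation}
\label{estimate}
|\Phi(0)|\leq M_2\delta,\qquad |\Phi(h)-\Phi(h')-Q(h-h')|\leq M_2\rho\,|h-h'|
\end{equation}
whenever $\delta\leq\rho\leq\rho_0$ and $|h|,|h'|\leq\rho$.

Indeed, near each $\tau$ in the compact set $\cT\cup\cT'$, the section $s_\tau$ is a power series with a uniform radius of convergence and a uniform bound. It has no constant term, and its linear term is given by Lemma \ref{triple}. We are evaluating it within distance $\rho$ of its center. The group laws are addition plus terms of degree at least two, and they have integral coefficients after a fixed rescaling. By the ultrametric inequality, the bounds for a sum do not depend on the number of terms. This proves (\ref{estimate}).

The groups $\Jac(C_i)(K)$ are compact. So there is an integer $N_0>0$ such that $s_{N_0r}$ maps a polydisc around $(C_1,C_2)$ into a small polydisc in the formal group. Decrease $\rho_0$ to fit in the first polydisc. Multiplication by the residue characteristic $p$ contracts the second one. So, as $j\to\infty$, the power series $s_{p^jN_0r}$ tends to zero in the Gauss norm. For $N=p^jN_0$ with $j$ large, depending on $\delta$, the estimates (\ref{estimate}) therefore also hold for $\Phi(h)=s_{Nr+\mu}(b+h)$.

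Choose $\rho\leq\rho_0$ with $M_1M_2\rho<1$. Then choose $\delta\leq\rho$ with $M_1M_2\delta\leq\rho$, and then $N$. The map $h\mapsto h-Q^{-1}\Phi(h)$ is a contraction of the ball $|h|\leq\rho$ into itself. Its fixed point is a zero of $s_{Nr+\mu}$. At that point, the curves $C_i$ have moved by at most $\rho$, and the triangles have diameter at most a constant times $\rho$. Since $\rho$ can be taken arbitrarily small, the proposition follows, and so does Theorem \ref{bad}.
\end{proof}

\end{document}
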